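\documentclass[oneside,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{lem}[thrm]{Lemma}
\newtheorem*{mainthm}{Theorem \ref{thm:main}}
\newtheorem*{mckaythm}{Theorem \ref{thm:mckay}}
\newtheorem*{exprop}{Proposition \ref{prop:irrational}}
\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thrm]{Remark}

\newcommand{\X}{\mathcal X}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\LL}{\mathbf L}
\newcommand{\TT}{\mathbf T}
\newcommand{\cC}{\mathtt C}
\newcommand{\cF}{\mathtt F}
\newcommand{\cG}{\mathtt G}
\newcommand{\cH}{\mathtt H}
\newcommand{\cN}{\mathtt N}
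\newcommand{\cP}{\mathtt P}
\newcommand{\cS}{\mathtt S}
\newcommand{\cT}{\mathtt T}
\newcommand{\cW}{\mathtt W}
\newcommand{\TF}{\mathtt{TF}}
\newcommand{\Per}{\mathtt{Per}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[The DT crepant resolution correspondence]{The Donaldson--Thomas crepant resolution correspondence without the hard Lefschetz condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare the stable pair invariants of any projective CY3 orbifold with the Donaldson--Thomas invariants of any projective crepant resolution of its coarse space, in every curve class. After a non-linear change of variables, the rational functions attached to the orbifold become the Donaldson--Thomas series of the resolution, summed over twists by exceptional divisors. The change of variables is independent of the curve class, and counts modifications of vector bundles along fibres of the resolution. For hard Lefschetz orbifolds and multi-regular classes we recover the theorem of Beentjes--Calabrese--Rennemo. An example shows that their formula fails in general.
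\end{abstract}

\maketitle

\section{Introduction}
A three-dimensional Calabi--Yau orbifold $\X$ is derived equivalent to a crepant resolution $Y$ of its coarse space, so one expects the Donaldson--Thomas (DT) invariants of the two to carry the same information. Bryan, Cadman and Young \cite{BCY} made this precise when $Y$ is the McKay resolution, under two assumptions. The orbifold must be \emph{hard Lefschetz}, meaning that no divisor of $Y$ is contracted to a point. The curve class $\beta$ must be \emph{multi-regular}, meaning that it comes from a curve class on $Y$. Their formula is
\begin{equation}\label{eq:BCY}
\frac{DT(\X)_\beta}{DT(\X)_0}=\frac{DT(Y)_\beta}{DT_{\mathrm{exc}}(Y)} .
\end{equation}
It was proved by Beentjes, Calabrese and Rennemo \cite{BCR}, who identified the left side with the stable pair series of $\X$ and showed that both sides expand one rational function.

Here we remove both assumptions and allow $Y$ to be any projective crepant resolution. The formula has to change: Appendix~\ref{sec:example} gives an orbifold with one stacky point for which the right side of \eqref{eq:BCY} is not rational.

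\begin{mainthm}
For every CY3 orbifold, every projective crepant resolution and every curve class, one change of variables takes the stable pair function of the orbifold to the DT series of the resolution, summed over twists by exceptional divisors.
\end{mainthm}

The proof is by wall-crossing in motivic Hall algebras. Two features separate it from the hard Lefschetz case.
\begin{enumerate}
\item \emph{Objects on a single fibre can have non-zero Euler pairing.} Crossing their walls therefore acts on generating series by a non-linear substitution. The denominators in \eqref{eq:BCY} are what is left of such substitutions when the pairing vanishes.
\item \emph{The two standard hearts are two tilts apart.} The tilts move surface-like objects in opposite directions, and we have to find one completion in which both wall-crossings converge.
\end{enumerate}

\subsection{Statement of results}
A \emph{CY3 orbifold} is a smooth irreducible Deligne--Mumford stack $\X$ of dimension three with generically trivial stabilisers, $\omega_\X\cong\cO_\X$, $H^1(\X,\cO_\X)=0$, and projective coarse space $g\colon\X\to X$. We fix an ample line bundle $A$ on $X$.

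\subsubsection{The orbifold series}
Let $N$ be the numerical Grothendieck group of $\X$, with Euler form $\chi(-,-)$, and put $\chi(\alpha)=\chi(\cO,\alpha)$. Let $N_0\subset N_{\le1}\subset N$ be generated by the sheaves of dimension $0$ and $\le1$, and let $N_1=N_{\le1}/N_0$. If $\alpha$ lifts $\beta\in N_1$, put $\beta\cdot A=\alpha\otimes A-\alpha\in N_0$. The \emph{Poisson torus} $\TT$ has $\Q$-basis $t^\alpha$, $\alpha\in N$, with
\[
t^\alpha t^{\alpha'}=(-1)^{\chi(\alpha,\alpha')}t^{\alpha+\alpha'},\qquad
\{t^\alpha,t^{\alpha'}\}=\chi(\alpha,\alpha')\,t^\alpha t^{\alpha'} .
\]
Let $PT(\X)_\alpha$ be the Behrend-weighted Euler characteristic \cite{Beh} of the space of stable pairs $\cO_\X\to G$ with $[G]=\alpha$; see \cite{PT}. Set
\[
PT_\beta=\sum_{\alpha\text{ lifting }\beta}PT(\X)_\alpha\,t^{[\cO[1]]+\alpha}.
\]
By \cite[Thm.~7.15]{BCR}, there is a product $h_0$ of factors $1-t^{2\beta'\cdot A}$, with each $\beta'$ non-zero and effective, such that $h_0PT_\beta\in\TT$. We write $f_\beta=(h_0PT_\beta)/h_0\in\Frac\TT$.

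\subsubsection{The series of a resolution}
Let $f\colon Y\to X$ be a projective crepant resolution. It is joined to the McKay resolution $Y_0$ by a chain of flops over $X$ \cite{Kol}, and we fix such a chain. The equivalences of \cite{BKR,CT} and \cite{BrFlop} then identify the bounded derived categories of $Y$ and $\X$. We call this category $\cD$. The identification matches the structure sheaves and commutes with restriction to open subsets of $X$. An object or divisor is \emph{vertical} if it is supported over a finite subset of $X$. Classes of vertical objects generate $N_0$.

Let $DT(Y)_\gamma$ be the Behrend-weighted Euler characteristic of the Hilbert scheme of subschemes $C\subset Y$ of dimension $\le1$ with $[\cO_C]=\gamma$. Define
\begin{equation}\label{eq:Zbeta}
Z_\beta(Y)=\sum_{D,\gamma}DT(Y)_\gamma\;t^{([\cO[1]]+\gamma)\otimes\cO_Y(D)} .
\end{equation}
Here $D$ runs over the integral combinations of exceptional divisors of $f$, and we keep the terms whose exponent is $[\cO[1]]$ plus a lift of $\beta$.

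\begin{defn}\label{def:bounded}
Let $\theta\colon N\to\Q$ be linear. A subset of $N$ is \emph{$\theta$-bounded} if its intersection $S$ with each coset of $N_0$ has two properties: $\theta$ is bounded below on $S$, and $\{\alpha\in S\mid\theta(\alpha)\le k,\ \chi(\alpha)\le m\}$ is finite for all $k,m$. We write $\Lambda_\theta$ for the ring of formal sums $\sum a_\alpha t^\alpha$ whose support is $\theta$-bounded and meets finitely many cosets.
\end{defn}

Fix an ample divisor $\omega$ on $Y$, put $\theta_\omega(\alpha)=\omega\cdot\ch_2(\alpha)$, and write $\Lambda_\omega=\Lambda_{\theta_\omega}$. This is a domain, and it contains $Z_\beta(Y)$ by Lemma~\ref{lem:support}.

\subsubsection{The change of variables}
A vector bundle $V$ on $\X$ is also a vector bundle on $Y_0$. It gives a reflexive sheaf $V_Y$ on $Y$, since $Y$ and $Y_0$ agree in codimension one. Let $Q_V(\alpha)$ be the set of coherent sheaves $I$ of rational sections of $V_Y$ that equal $V_Y$ outside finitely many fibres of $f$ and satisfy $[I[1]]=\alpha$. We shall see that it is a constructible subset of a Quot scheme. With $\nu_B$ the Behrend function of the moduli stack of objects of $\cD$, set
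\[
Z_V(Y)=\sum_\alpha e\bigl(Q_V(\alpha),\nu_B\bigr)\,t^\alpha\in\Lambda_\omega .
\]

\begin{mainthm}
Let $\X$ be a CY3 orbifold and $Y$ a projective crepant resolution of $X$. There is a unique field homomorphism $\kappa\colon\Frac\TT\to\Frac\Lambda_\omega$ such that
\[
\nu_B(V)\,\kappa\bigl(t^{[V[1]]}\bigr)=Z_V(Y)\quad\text{for every vector bundle $V$ on $\X$.}
\]
It fixes $t^\alpha$ whenever $\chi(N_0,\alpha)=0$, and
\[
\kappa(f_\beta)=Z_\beta(Y)\quad\text{for every }\beta\in N_1 .
\]
\end{mainthm}

The terms of \eqref{eq:Zbeta} with $\ch_1=0$ form the usual DT series of $Y$, and $\kappa$ is injective. So, given $\kappa$, each of the two curve counting theories determines the other. For the McKay resolution we prove more.

\begin{mckaythm}
For the function $\theta$ of \eqref{eq:theta}, the change of variables for $Y_0$ is the Poisson automorphism $\exp\{-w_Y,-\}\circ\exp\{w_\X,-\}$ of $\Lambda_\theta$. Here $w_\X$ counts $0$-dimensional sheaves on $\X$, and $w_Y$ counts pure $2$-dimensional vertical sheaves on $Y_0$.
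\end{mckaythm}

\begin{rmk}
Suppose that $\X$ is hard Lefschetz. Then $N_0$ consists of classes of dimension $\le1$ on $Y$, and the Euler form vanishes on such classes. If $\beta$ is multi-regular, $\kappa$ therefore fixes $f_\beta/t^{[\cO[1]]}$, and only $D=0$ contributes to \eqref{eq:Zbeta}. As $f_0=t^{[\cO[1]]}$, we get
\[
f_\beta/t^{[\cO[1]]}=Z_\beta(Y)/Z_0(Y).
\]
For $Y=Y_0$ this is the equality of rational functions \eqref{eq:BCY} proved in \cite{BCR}. If $\beta$ is not multi-regular, a single non-zero $D$ contributes. In this case the theorem answers a question raised in \cite[\S1.3.3]{BCR}.
\end{rmk}

\begin{rmk}\label{rmk:line}
If $V$ is a line bundle, then $\nu_B(V)=-1$, and $-Z_V(Y)$ is the sum, over vertical divisors $D$, of the twists of $DT_{\mathrm{exc}}(Y)$ by $V_Y(D)$. So when the functionals $\chi(-,V)$ of line bundles span the dual of $N_0\otimes\Q$, the theorem involves rank one invariants only. Appendix~\ref{sec:example} illustrates this.
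\end{rmk}

No monomial substitution could do the work of $\kappa$.

\begin{exprop}
For the general hypersurface of degree $18$ in $\PP(1,1,1,6,9)$ there is a curve class $\beta$ such that $DT(Y)_\beta/DT_{\mathrm{exc}}(Y)$ is not the expansion of a rational function.
\end{exprop}

\subsection{Outline of proofs}
We pass from stable pairs on $\X$ to torsion-free sheaves on $Y$ in four steps. The first three are governed by a linear function $\theta$ for which the points of $Y_0$ are stable sheaves on $\X$.

We first cross the walls of the $1$-dimensional sheaves on $\X$ whose general slice is $\theta$-negative. This only re-expands $f_\beta$. To see it, we interpolate by a sequence of series obtained by twisting with $A^n$, and show that the sequence obeys a linear recurrence (Section~\ref{sec:reexp}).

Next we cross the walls of the $\theta$-non-negative $0$-dimensional sheaves. The resulting objects live in a tilt of $\Coh(\X)$, which turns out to be a tilt of $\Coh(Y_0)$ too. The third step undoes this second tilt. Its convergence in $\Lambda_\theta$ is Proposition~\ref{prop:small}, which rests on the freedom to perturb $\theta$.

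Finally, each flop preserves all polynomial relations among the series $Z_V$ and $Z_\beta$ (Section~\ref{sec:flops}).

\subsection{Variants}
The same proof applies to unweighted Euler characteristics, once the sign is dropped from the product of $\TT$. The Hilbert scheme invariants of $\X$ are obtained from $PT_\beta$, for any $\beta$, by the wall-crossing of \cite[Thm.~6.10, Lem.~6.11]{BCR}. We do not treat quasi-projective orbifolds, and we do not evaluate $Z_V(Y)$ in closed form.

\subsection{Previous work}
In the hard Lefschetz case, \cite{BCR} builds on work of Bryan and Steinberg \cite{BS}. Point classes were treated by Calabrese \cite{CalCRC}, and toric orbifolds with transverse $A$-singularities by Ross \cite{Ross}. See \cite{BP} for a recent application.

Beyond that case, the closest result is due to Toda \cite{TodaP2}. For a single point of type $\frac13(1,1,1)$, he expresses each stable pair invariant of $\X$ as a polynomial in those of $Y$ and in sheaf counts on local $\PP^2$. Twists by the exceptional divisor already occur in his proof. He notes the difficulty of phrasing the result through generating series, and hopes for a general form of \eqref{eq:BCY}.

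The wall-crossing formalism is that of Joyce and Song, Kontsevich and Soibelman, and Bridgeland \cite{Joy,JS,KS,BrHall}. We use it through nested torsion pairs, as in \cite{TodaHall,BCR}. Describing a wall-crossing automorphism by framed counts follows Nagao \cite{Nag}. Brown and Shipman \cite{BrSh} compare the two hearts of the local McKay correspondence by torsion pairs, and Lemma~\ref{lem:depth} adapts an argument of \cite[\S10]{BrK3}. Lemma~\ref{lem:abel} is a variant of \cite[Lem.~8.14]{BCR}. Section~\ref{sec:flops} uses the method of the flop formulas in \cite{TodaFlop,CalFlop}.

\subsection{Conventions}
The ground field is $\C$. Results of \cite{BCR} are numbered as in the arXiv version of October 2018. We write $H^i_\X$ and $H^i_Y$ for cohomology sheaves on $\X$ and on $Y$. A \emph{torsion class} is a full subcategory closed under quotients and extensions. In a Noetherian abelian category a torsion class $\cT$ gives a torsion pair $(\cT,\cT^\perp)$.

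\section{Preliminaries}

\subsection{Slope stability}
Fix a self-dual generating vector bundle $U$ on $\X$, of rank $r$. Put $\deg(\alpha)=\chi(U,\alpha)$ and $l(\beta)=\deg(\beta\cdot A)$. Non-zero $0$-dimensional sheaves have positive degree, and those of bounded degree form a bounded family. A sheaf $G\in\Coh_{\le1}(\X)$ has a curve class $\beta_G\in N_1$ and a slope $\nu(G)=\deg(G)/l(\beta_G)$, with $\nu(G\otimes A)=\nu(G)+1$; see \cite{Nir}. Let $\cT_{\nu,n}$ and $\cF_{\nu,n}$ consist of the sheaves whose Harder--Narasimhan slopes are all $\ge n$, respectively all $<n$. We write $\beta'\le\beta$ if $\beta-\beta'$ is effective.

\begin{prop}[{\cite[Cor.~2.2, Thm.~2.6, Lem.~2.9, Prop.~7.1, Lem.~7.2]{BCR}}]\label{prop:nironi}
Let $\beta\in N_1$.
\begin{enumerate}
\item There are finitely many $\beta'$ with $0\le\beta'\le\beta$.
\item Pure sheaves of curve class $\beta$ with slopes in a bounded interval form a bounded family. So do pure sheaves of a fixed numerical class with slopes bounded on one side.
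\item The torsion pair $(\cT_{\nu,n},\cF_{\nu,n})$ is open.
\item The degree of a quotient of $\cO_\X$ of curve class $\beta$ is bounded below.
\end{enumerate}
\end{prop}

\subsection{The McKay resolution}
In this subsection $Y=Y_0$. For $y\in Y$, the object $\cO_y$ is a $0$-dimensional quotient sheaf of $\cO_\X$, whose class is the class $\pt$ of a non-stacky point. For a vector bundle $V$ on $\X$ we get $\Ext^i(V,\cO_y)=0$ for $i\ne0$, so $V$ is a vector bundle on $Y$. Define
\begin{equation}\label{eq:theta}
\theta=\deg-r\chi\colon N\to\Z .
\end{equation}
Let $R$ be the dual on $Y$ of $U$, and put $\omega_0=c_1(R)$. Riemann--Roch gives
\begin{equation}\label{eq:thetaY}
\theta(\alpha)=\omega_0\cdot\ch_2(\alpha)+\ch_2(R)\cdot\ch_1(\alpha)\qquad\text{for $\alpha$ of rank }0 .
\end{equation}
The fibre of $R$ at $y$ is the quotient $\Hom(U,\cO_y)$ of $g_*(U^\vee)$. This quotient determines $y$ because $U$ is generating \cite[\S6]{OS}. Hence $\omega_0$ is $f$-ample.

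We have $\theta(\pt)=0$. The space $H^0(\X,\cO_y)$ is spanned by a section that generates $\cO_y$. So a non-zero proper subsheaf of $\cO_y$ on $\X$ has $\chi=0$, and therefore $\theta>0$. Such subsheaves have finitely many classes. Thus every linear function $\vartheta\colon N_0\to\R$ that is close to $\theta$ and kills $\pt$ is also positive on them. For such $\vartheta$, the Harder--Narasimhan filtration for the slope $-\vartheta/\deg$ gives an open torsion pair on $\Coh_0(\X)$:
\begin{align*}
\cT_\vartheta&=\{M\mid\vartheta<0\text{ on all non-zero quotients of }M\},\\
\cF_\vartheta&=\{M\mid\vartheta\ge0\text{ on all subsheaves of }M\}.
\end{align*}
Each $\cO_y$ is stable of slope $0$, and so lies in $\cF_\vartheta$.

\begin{lem}\label{lem:depth}
Let $E\in\cD$ satisfy $H^i_\X(E)=0$ for $i<0$, and suppose that the maximal $0$-dimensional subsheaf $M$ of $H^0_\X(E)$ lies in $\cF_\vartheta$. Then $H^i_Y(E)=0$ for $i<-1$, and $H^{-1}_Y(E)$ is zero or pure of dimension two, with exceptional support.
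\end{lem}
\begin{proof}
We have $\Hom(\cO_y,E[i])=0$ for $i<0$. If $\Hom(\cO_y,E)=\Hom(\cO_y,M)$ is non-zero, then $\cO_y$ is a stable factor of the slope $0$ part of $M$. This happens for finitely many $y$. By Serre duality, the minimal free resolution $E^\bullet$ of $E$ at any other point of $Y$ lies in degrees $\ge-2$.

Suppose that $F=H^{-k}_Y(E)$ is the lowest non-zero cohomology sheaf and that $k\ge1$. Its support is exceptional, as $\X$ and $Y$ agree over the smooth locus of $X$. It has no closed associated point, since $\Hom(\cO_y,F)=\Hom(\cO_y,E[-k])=0$. Outside a finite set, $F$ embeds in the cokernel of $E^{-k-1}\to E^{-k}$, which has projective dimension $\le2-k$. So all associated points of $F$ have codimension between $1$ and $2-k$.
\end{proof}

\subsection{Completions}\label{sec:completions}
Here $\theta\colon N\to\Q$ is any linear function. If $S$ and $S'$ are $\theta$-bounded and each lies in one coset of $N_0$, then $S+S'$ is $\theta$-bounded and $S\times S'\to S+S'$ has finite fibres. So $\Lambda_\theta$ is a Poisson algebra. It is a domain, because every non-zero element has a lowest term for a group order that compares first the coset, then $\theta$, then $\chi$.

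Call $c\in N_0$ \emph{positive} if $\theta(c)>0$, or if $\theta(c)=0$ and $\chi(c)>0$. A $\theta$-bounded set of positive classes generates a $\theta$-bounded monoid, in which each element is a sum of generators in finitely many ways. Indeed, a bound on $\theta$ bounds the number of summands with $\theta>0$, and bounds their $\chi$ from below. A bound on $\chi$ then leaves finitely many choices.

So if $w\in\Lambda_\theta$ is supported on positive classes, then $\exp\{w,-\}$ is a Poisson automorphism of $\Lambda_\theta$. It fixes the subring
\[
\TT^c=\operatorname{span}\{t^\alpha\mid\chi(N_0,\alpha)=0\}.
\]
For the function \eqref{eq:theta} we write $\theta'(\beta)=\theta(\beta\cdot A)$ and $\theta'(G)=\theta'(\beta_G)$. Let $\beta$ be non-zero and effective. Then $\beta\cdot A$ is positive if $\theta'(\beta)\ge0$, and $-\beta\cdot A$ is positive otherwise. Hence $1-t^{2\beta\cdot A}$ is a unit, and $f_\beta\in\Lambda_\theta$.

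\section{Categories and pairs}
We count objects of two types.
\begin{itemize}
\item $\cS_1$ consists of the $E\in\cD$ isomorphic to $\cO[1]$ over the complement of a closed subset of $X$ of dimension $\le1$.
\item For a vector bundle $V$ on $\X$, the class $\cS_V$ consists of the $E\in\cD$ isomorphic to $V[1]$ over the complement of a finite subset of $X$.
\end{itemize}
Let $\cS$ be one of these, and let $B$ be $\X$ or a projective crepant resolution. We use the heart $\Coh^\flat(B)=\langle\Coh_{\le1}(B)^\perp[1],\Coh_{\le1}(B)\rangle$, in which $\Coh_{\le1}(B)$ is a Serre subcategory.

\begin{defn}
For torsion classes $\cT\subset\cT'$ in $\Coh_{\le1}(B)$, let $\cP(\cT,\cT')$ consist of the $E\in\cS\cap\Coh^\flat(B)$ such that $H^{-1}(E)$ is torsion-free, $H^0(E)\in\cT'$ and $\Hom(\cT,E)=0$. Put $\cP(\cT)=\cP(\cT,\cT)$.
\end{defn}

For $B=Y$, the class $\cP(0)$ consists of the shifted torsion-free sheaves in $\cS$. We call it $\TF(Y)$. For $B=\X$ and $\cS=\cS_1$, the objects of $\cP(\cT)$ are the $(\cT,\cT^\perp)$-pairs of \cite[Def.~3.9]{BCR}, and $\cP(\Coh_0(\X))$ consists of the stable pairs \cite[Lem.~3.11, Prop.~3.16]{BCR}.

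\begin{defn}\label{def:crossing}
Let $\cP$ be a class of objects in a heart, and $\cW$ a subcategory of that heart. Put
\[
\cP_-=\{E\in\cP\mid\Hom(\cW,E)=0\},\qquad\cP_+=\{E\in\cP\mid\Hom(E,\cW)=0\}.
\]
We call $(\cP,\cW)$ a \emph{crossing} if each of the following is equivalent to $E\in\cP$:
\begin{enumerate}
\item there is an exact sequence $0\to W\to E\to E_-\to0$ with $W\in\cW$, $E_-\in\cP_-$;
\item there is an exact sequence $0\to E_+\to E\to W\to0$ with $E_+\in\cP_+$, $W\in\cW$.
\end{enumerate}
\end{defn}
The vanishing conditions make both sequences unique and functorial in $E$.

\begin{lem}\label{lem:crossing}
Let $\cW=\cT'\cap\cT^\perp$. If $\cS=\cS_V$, assume that $\cW$ consists of vertical objects. Then $(\cP(\cT,\cT'),\cW)$ is a crossing, with $\cP_-=\cP(\cT')$ and $\cP_+=\cP(\cT)$.
\end{lem}
\begin{proof}
Every object of $\cT'$ is an extension of an object of $\cW$ by one of $\cT$. This identifies $\cP_\pm$. Both kinds of extension clearly lie in $\cP(\cT,\cT')$.

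Let $E\in\cP(\cT,\cT')$. For (2), let $W$ be the $\cT^\perp$-quotient of $H^0(E)$. For (1), consider a subobject $G\subset E$ in $\Coh_{\le1}(B)$. The sheaf $H^{-1}(E/G)$ lies between $H^{-1}(E)$ and its reflexive hull, and $H^0(E/G)$ is a quotient of $H^0(E)$. So ascending chains of such $G$ stabilise, and $E$ has a maximal subobject $W\in\cT'$. Then $W\in\cW$ and $E/W\in\cP(\cT')$.
\end{proof}

\section{Wall-crossing}

\subsection{Hall algebras}
Let $\mathfrak M$ be the stack of objects of $\cD$ without negative self-extensions \cite{Lie}. The hearts $\Coh^\flat(B)$ and $\Coh(Y)[1]$ are open in $\mathfrak M$ \cite[\S4.1]{BCR}. Each has a motivic Hall algebra, in whose product the subobject is written first. An element is \emph{regular} if it is a combination of classes of varieties over $\mathfrak M$, with coefficients in $K(\mathrm{Var})_\Q[\LL^{-1},[\PP^n]^{-1}:n\ge1]$.

\begin{thrm}[{\cite[Thms.~5.1, 5.2]{BrHall}, \cite[\S2]{TodaHall}, \cite[\S5.3]{BCR}}]\label{thm:integration}
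Regular elements are closed under the product and under $\{x,y\}=(x*y-y*x)/(\LL-1)$. There is a linear map $I$ from regular elements to $\TT$ that preserves brackets, and sends a variety $Q$ of objects of class $\alpha$ to $e(Q,\nu_B)\,t^\alpha$.
\end{thrm}

A class of objects $\cP$ is \emph{$\theta$-admissible} if its numerical classes form a $\theta$-bounded set, and its objects of each numerical class form a constructible subset of a finite type open substack of $\mathfrak M$. It then defines a formal sum $[\cP]$ of Hall algebra elements.

\begin{defn}
Let $\cW$ be a category of sheaves on some $B$, possibly shifted by one. We call $\cW$ \emph{small} if it is $\theta$-admissible, is closed under extensions and summands, and satisfies one of the following:
\begin{enumerate}
\item[(a)] its non-zero objects are vertical and have positive class;
\item[(b)] its non-zero objects are $1$-dimensional sheaves on $\X$.
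\end{enumerate}
\end{defn}
In either case $\log[\cW]$ is defined and has $\theta$-bounded support. Case (b) will only be applied to pairs on $\X$, whose curve classes are effective. So all products below are finite sums in each numerical class.

\subsection{The no-poles theorem}
The next result is Joyce's \cite[Thm.~8.7]{Joy}. We need it for categories that are only known to be constructible, so we give a version of his torus argument.

\begin{prop}\label{prop:nopoles}
If $\cW$ is small, then $(\LL-1)\log[\cW]$ is regular.
\end{prop}
\begin{proof}
Fix a numerical class. In this class, $\log[\cW]$ is a finite sum $\sum_n\frac{(-1)^{n-1}}n[\mathfrak F_n]$, where $\mathfrak F_n$ parametrises sheaves $E$ with a filtration by $n$ non-zero factors in $\cW$. By boundedness, there is a vector bundle $U'$ such that each $E$ is generated by $\Hom(U',E)$ and $\Ext^{>0}(U',E)=0$. Let $Q_n\to\mathfrak F_n$ be the $\GL_d$-torsor of bases of $\Hom(U',E)$. It is a constructible subset of a flag Quot scheme. With $T\subset\GL_d$ the diagonal torus,
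\[
[\mathfrak F_n]=[\GL_d/T]^{-1}[Q_n/T],
\]
and $[\GL_d/T]$ is a unit of the coefficient ring.

The diagonal matrices induced by filtered endomorphisms of $E$ form a unital subalgebra of $\C^d$. Hence every stabiliser in $T$ is the subtorus attached to a set partition $\pi$ of $\{1,\dots,d\}$. Let $Q_n^\pi$ be the fixed locus of this subtorus. A point of it consists of a decomposition $E=\bigoplus_{b\in\pi}E_b$ compatible with the basis, a filtration of each $E_b$ with $n_b\ge1$ non-zero factors in $\cW$, and a way of merging these into $n$ steps. The number of mergings is the coefficient of $\prod x_b^{n_b}$ in $(\prod_b(1+x_b)-1)^n$. Since $\log\prod_b(1+x_b)$ has no mixed terms,
\[
\sum_n\frac{(-1)^{n-1}}n[Q^\pi_n/T]=0\qquad\text{if }|\pi|\ge2 .
\]
By M\"obius inversion over $\pi$, we may replace each $Q_n$ by the locus $Q_n^\circ$ where the stabiliser is the scalars. Write $T=\C^*\times T'$. Then $(\LL-1)[Q_n^\circ/T]=[Q_n^\circ/T']$, which is regular because $T'$ acts freely.
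\end{proof}

\subsection{The numerical wall-crossing formula}
Put $w(\cW)=I((\LL-1)\log[\cW])$. Set $a=1-\LL$ if $\cS=\cS_1$, and $a=[\Aut V]$ if $\cS=\cS_V$. Call $\cP\subset\cS$ \emph{$\theta$-good} if it is $\theta$-admissible and $a[\cP]$ is regular. In that case define $Z(\cP)=I(a[\cP])$.

\begin{prop}\label{prop:WC}
Let $(\cP,\cW)$ be a crossing with $\cP\subset\cS$ and $\cW$ small. If one of $\cP_\pm$ is $\theta$-good, then so is the other, and
\[
Z(\cP_+)=\exp\{w(\cW),-\}\,Z(\cP_-).
\]
\end{prop}
\begin{proof}
In each numerical class, $\cP$ is the image of a finite type stack of extensions. So $\cP$ is $\theta$-admissible. An object of $\cP$ lies outside $\cP_+$ exactly when it has a non-zero quotient in $\cW$ with kernel in $\cP$. In each class this locus is again the image of a finite type stack. So $\cP_+$ is $\theta$-admissible, and the dual argument treats $\cP_-$.

The uniqueness of the two sequences in Definition~\ref{def:crossing} gives $[\cW]*[\cP_-]=[\cP]=[\cP_+]*[\cW]$. Thus $[\cP_+]=\exp\{(\LL-1)\log[\cW],-\}[\cP_-]$. Now apply Proposition~\ref{prop:nopoles} and Theorem~\ref{thm:integration}.
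\end{proof}

\begin{lem}\label{lem:TF}
Suppose that $\TF(Y)$ is $\theta$-good. Then $Z(\TF(Y))$ equals $\sum_\beta Z_\beta(Y)$ if $\cS=\cS_1$, and equals $Z_V(Y)$ if $\cS=\cS_V$.
\end{lem}
\begin{proof}
For $\cS_1$, the objects are the $I_C(D)[1]$ with $\dim C\le1$ and $D$ exceptional. The exceptional divisors are numerically independent, by the negativity lemma, so the class determines $D$. As $H^1(\cO_Y)=0$, these objects form an open substack of $\mathfrak M$, which is a union of Hilbert schemes times $B\C^*$. The factor $B\C^*$ changes the sign of the Behrend function, and $a=1-\LL$ corrects this.

For $\cS_V$, let $D_v$ be the sum of the vertical prime divisors. Every $I\in Q_V(\alpha)$ lies in $V_Y(nD_v)$ for some $n$, with vertical quotient. For fixed $n$ these $I$ form a constructible, $\Aut V$-invariant subset of a Quot scheme. An isomorphism between two members of $Q_V(\alpha)$ is an automorphism of $V$ outside a finite subset of $\X$, so it extends to $V$. Hence the groupoid $Q_V(\alpha)/\Aut V$ is the part of $\TF(Y)$ of class $\alpha$.

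Over $\C$, a countable constructible cover of a finite type constructible set has a finite subcover. So one value of $n$ suffices. The group $\Aut V$ is special, being the unit group of a finite-dimensional algebra. Therefore $a[\TF(Y)]=\sum_\alpha[Q_V(\alpha)]$.
\end{proof}

\section{Re-expansion of stable pair invariants}\label{sec:reexp}
In this section $\cS=\cS_1$, the function $\theta$ is \eqref{eq:theta}, and orthogonals are taken in $\Coh_{\le1}(\X)$. Define the torsion class
\[
\cG=\{G\in\Coh_{\le1}(\X)\mid\theta'(Q)<0\text{ for every $1$-dimensional quotient $Q$ of }G\}.
\]
It contains $\Coh_0(\X)$ and is invariant under $\otimes A$. Its orthogonal $\cG^\perp$ consists of the pure sheaves with $\theta'\ge0$ on all subsheaves. Indeed, a subsheaf with $\theta'<0$ and minimal $l$ lies in $\cG$.

\subsection{Boundedness results}
For $n\in\Z$, put $\cN_n=(\cG^\perp\cap\cT_{\nu,n})\cup(\cG\cap\cF_{\nu,n})$. This consists of pure sheaves.

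\begin{lem}\label{lem:abel}
The classes of objects of $\cN_n$ form a $\theta$-bounded set, and the objects of each class form a bounded family.
\end{lem}
\begin{proof}
The second claim is Proposition~\ref{prop:nironi}(2). For the first, fix $\beta_G$, and let $0=G_0\subset\dots\subset G_s=G$ be the Harder--Narasimhan filtration.

Let $G\in\cG^\perp\cap\cT_{\nu,n}$. Write the factors as $S_j\otimes A^{k_j}$, with $\nu(S_j)\in[n,n+1)$ and $k_1\ge\dots\ge k_s\ge k_{s+1}=0$. Then
\[
[G]=\sum_j[S_j]+\sum_j(k_j-k_{j+1})\,\beta_{G_j}\cdot A,\qquad\theta'(G_j)\ge0 .
\]
Let $G\in\cG\cap\cF_{\nu,n}$. Write the factors as $S_j\otimes A^{-k_j}$, with $\nu(S_j)\in[n-1,n)$ and $0=k_0\le k_1\le\dots\le k_s$. Then
\[
[G]=\sum_j[S_j]-\sum_j(k_j-k_{j-1})\,\beta_{G/G_{j-1}}\cdot A,\qquad\theta'(G/G_{j-1})<0 .
\]
In both cases $\sum[S_j]$ takes finitely many values. The rest lies in a monoid generated by finitely many positive classes.
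\end{proof}

\begin{lem}\label{lem:Gopen}
The torsion pair $(\cG,\cG^\perp)$ is open, and $\cP(\cG)$ is $\theta$-good.
\end{lem}
\begin{proof}
Let $G$ vary in a bounded family. Its maximal pure quotient $\bar G$ then varies in a bounded family too, say with slopes in $[-n,n)$. The $\cG$-part of $\bar G$ lies in $\cN_n$. The quotient by it lies in $\cN_{-n}$, and is the $\cG^\perp$-quotient of $G$. By Lemma~\ref{lem:abel} and Section~\ref{sec:completions}, the class of this quotient lies in a finite set $K$.

Now $G\notin\cG$ if and only if $G$ has a $1$-dimensional quotient $Q$ with $[Q]\in K$ and $\theta'(Q)\ge0$. Likewise $G\notin\cG^\perp$ if and only if $G$ is impure or has a quotient $Q$ with $[Q]\in K$ and $\theta'(Q)>\theta'(G)$. Both conditions are closed, as Quot schemes are proper.

For an open torsion pair with $\Coh_0(\X)\subset\cT$, the stack $\cP(\cT)$ is open in $\mathfrak M$ \cite[Prop.~4.6]{BCR}. So $\cP(\cG)$ is open. By \cite[Prop.~3.15]{BCR}, each $E\in\cP(\cG)$ has a three-step filtration with successive factors in $\cT_{\nu,0}$, $\cP(\cT_{\nu,0})$ and $\cF_{\nu,0}$. The outer factors lie in $\cN_0$. The objects of $\cP(\cT_{\nu,0})$ of a given curve class form a bounded family \cite[Prop.~7.6]{BCR}. Hence $\cP(\cG)$ is $\theta$-admissible.

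Finally, no non-zero class is represented in both $\cG$ and $\cG^\perp$. Under this condition $(\LL-1)[\cP(\cG)]$ is regular, by \cite[Cor.~6.2]{BCR}.
\end{proof}

Put $\cG_n=\cG\cap\cT_{\nu,n}$ and $\cW_n=\cG\cap\cG_n^\perp$. Then $\cW_n=\cW_0\otimes A^n$.

\begin{lem}
The categories $\cW_n$ are small.
\end{lem}
\begin{proof}
It suffices to treat $n=0$. A sheaf $G\in\cW_0$ is pure. Starting from $G$, pass alternately to the $\cT_{\nu,0}$-part and to the $\cG$-part. No non-zero subsheaf of $G$ lies in both torsion classes. So this chain decreases strictly until it reaches $0$. Its factors lie in $\cN_0$, and there are at most $l(\beta_G)$ of them. By Lemma~\ref{lem:abel}, the classes of $\cW_0$ are $\theta$-bounded and the objects of each class are bounded.

The subsheaves in $\cT_{\nu,0}$ of a bounded family of pure sheaves form a bounded family. As $\cG_0$ is open, having a non-zero subsheaf in $\cG_0$ is therefore a constructible condition.
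\end{proof}

\subsection{The recurrence}
We write a subscript $\beta$ for the part of a series of curve class $\beta$.

\begin{thrm}\label{thm:reexp}
For every $\beta\in N_1$ we have $Z(\cP(\cG))_\beta=f_\beta$ in $\Lambda_\theta$.
\end{thrm}
\begin{proof}
We first show that $\cP(\cG_n)$ consists, in a fixed numerical class and for $n\gg0$, exactly of the stable pairs. The stable pairs $\cO_\X\to G$ of that class are bounded. They lie in $\cP(\cG_n)$ once $n$ exceeds all slopes of $G$, because $\Hom(\Coh_{\le1}(\X),\cO[1])=0$. Conversely, let $E\in\cP(\cG_n)$, with $H^{-1}_\X(E)=I_C$ and $H^0_\X(E)=Q$. The sum $\deg\cO_C+\deg Q$ is fixed, $\deg\cO_C$ is bounded below, and $\deg Q\ge n\,l(\beta_Q)$. So $Q$ is $0$-dimensional for $n\gg0$, and $E$ is a stable pair.

By Lemma~\ref{lem:crossing} and Proposition~\ref{prop:WC},
\[
Z(\cP(\cG_n))=\exp\{w(\cW_n),-\}\,Z(\cP(\cG)).
\]
Here $w(\cW_n)$ arises from $w(\cW_0)$ by the substitution $t^\alpha\mapsto t^{\alpha+n\beta_\alpha\cdot A}$. Take $n=2m$ and expand the exponential. At most $l(\beta)$ brackets contribute in curve class $\beta$. Each gives a sign independent of $m$, times a polynomial in $m$ of degree $\le2$. Writing $z_m=Z(\cP(\cG_{2m}))_\beta$, we obtain
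\[
z_m=Z(\cP(\cG))_\beta+\sum_{0<\beta'\le\beta}p_{\beta'}(m)\,t^{2m\beta'\cdot A},
\]
where the $p_{\beta'}$ are polynomials of degree $\le2l(\beta)$ with coefficients in $\Lambda_\theta$.

Let $\sigma$ be the shift $m\mapsto m+1$, and put
\[
h(\sigma)=\prod_{0<\beta'\le\beta}\bigl(\sigma-t^{2\beta'\cdot A}\bigr)^{2l(\beta)+1}.
\]
This operator kills the last sum, so $h(\sigma)z_m=h(1)Z(\cP(\cG))_\beta$ for all $m$. As $m\to\infty$, each coefficient of $z_m$ stabilises at that of $PT_\beta$. Since $h$ has finitely many terms, $h(1)PT_\beta=h(1)Z(\cP(\cG))_\beta$ as formal sums. Multiply by $h_0$, and then cancel the unit $h_0h(1)$ in $\Lambda_\theta$.
\end{proof}

\section{The correspondence for the McKay resolution}\label{sec:mckay}
In this section $Y=Y_0$, the function $\theta$ is \eqref{eq:theta}, and $\cS$ is $\cS_1$ or $\cS_V$.

\subsection{A common tilt}
Define the torsion class $\cH=\{G\in\cG\mid\Hom(G,\cF_\theta)=0\}$, and let $\cH^\perp$ be its orthogonal in $\Coh(\X)$. Note that $\cH\cap\Coh_0(\X)=\cT_\theta$.

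\begin{lem}\label{lem:H}
We have $\cG\cap\cH^\perp=\cF_\theta$, and this category is small.
\end{lem}
\begin{proof}
Smallness is immediate from $\deg=\theta+r\chi$, and clearly $\cF_\theta\subset\cG\cap\cH^\perp$.

Fix $G\in\cG$, and consider the quotients $M=G/K$ that lie in $\cF_\theta$. Then $K\in\cG$, since $K/K'$ and $G/K'$ have the same curve class for every $K'\subset K$. The pure quotient of $K$ embeds in that of $G$, so it lies in $\cG\cap\cF_{\nu,n}$ for a fixed $n$. The $0$-dimensional part of $K$ has finitely many possible classes. Since $\theta(K)\le\theta(G)$ and $\chi(K)\le\chi(G)$, Lemma~\ref{lem:abel} leaves finitely many classes for $K$.

We can therefore choose $M$ of maximal degree. Then $K\in\cH$, because $\cF_\theta$ is closed under extensions and subsheaves. If also $G\in\cH^\perp$, then $K=0$.
\end{proof}

Consequently, the $\cG$-part of a sheaf in $\cH^\perp$ is its maximal $0$-dimensional subsheaf, and lies in $\cF_\theta$. In particular $\theta'\ge0$ on $\cH^\perp\cap\Coh_{\le1}(\X)$. Consider the tilted heart
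\[
\cC=\{E\in\cD\mid H^0_\X(E)\in\cH^\perp,\ H^1_\X(E)\in\cH,\ H^i_\X(E)=0\text{ otherwise}\}.
\]
Put $\cT_Y=\cC\cap\Coh(Y)$ and $\cF_Y=\cC[-1]\cap\Coh(Y)$.

\begin{prop}\label{prop:tilt}
The pair $(\cT_Y,\cF_Y)$ is a torsion pair on $\Coh(Y)$, with tilt $\cC=\langle\cF_Y[1],\cT_Y\rangle$. The non-zero sheaves in $\cF_Y$ are vertical and pure of dimension two.
\end{prop}
\begin{proof}
Let $E\in\cC$. As $\cO_y\in\cC$, we have $\Ext^{<0}(E,\cO_y)=0$ for all $y$, so $H^i_Y(E)=0$ for $i>0$. Lemma~\ref{lem:depth} gives $H^i_Y(E)=0$ for $i<-1$. A bounded heart lying in degrees $[-1,0]$ of another is the tilt of it at the stated pair \cite[Lem.~1.1.2]{Pol}.

Let $0\ne F\in\cF_Y$. By Lemma~\ref{lem:depth}, it is pure of dimension two with exceptional support. So the sheaves $M^i=H^i_\X(F[1])$ have dimension $\le1$, and \eqref{eq:thetaY} gives
\[
\omega_0\cdot A\cdot\ch_1(F)=\theta([F\otimes A]-[F])=\theta'(M^1)-\theta'(M^0)\le0 .
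\]
For an exceptional prime divisor $D$, the number $\omega_0\cdot A\cdot D$ is zero if $D$ is vertical and positive otherwise. Hence $F$ is vertical.
\end{proof}

\subsection{Boundedness of the second tilt}

\begin{prop}\label{prop:small}
The category $\cF_Y[1]$ is small.
\end{prop}
\begin{proof}
Let $0\ne F\in\cF_Y$, and put $M^i=H^i_\X(F[1])$. Then $M^0\in\cF_\theta$ and $M^1\in\cT_\theta$, so
\[
\theta(F[1])=\theta(M^0)-\theta(M^1)\ge0 .
\]
Equality forces $M^1=0$, and then $\chi(F[1])=\deg(M^0)/r>0$. Thus the class of $F[1]$ is positive.

We claim that $\deg M^1$ is bounded when $\theta(F[1])\le k$. Granting this, an upper bound on $\chi(F[1])$ also bounds $\deg M^0$, so $F$ varies in a bounded family. Within a bounded family, the conditions on cohomology sheaves that define $\cF_Y$ are constructible. So the claim implies the proposition.

In $\cC$, the object $M^1[-1]$ is a quotient of $F[1]$, and $\cF_Y[1]$ is closed under quotients. Hence $M^1=F'[2]$ with $F'\in\cF_Y$. Let $\vartheta$ be close to $\theta$, with $\vartheta(\pt)=0$. By Lemma~\ref{lem:depth}, objects of $\cF_\vartheta$ lie in degrees $\ge-1$ on $Y$, so they receive no maps from $F'[2]$. Therefore $M^1\in\cT_\vartheta$, and $\vartheta(M^1)\le0$.

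On the other hand $\theta(M^1)\ge-k$. Taking $\vartheta=\theta\pm\eta$, we get $|\eta(M^1)|\le k$ for all $\eta$ in a fixed neighbourhood of $0$ in the dual of $(N_0\otimes\R)/\R\pt$. So $\ch_1(F')$ and $\ch_2(F')$ take finitely many values.

It remains to bound the point part. Use slopes with respect to an ample divisor $H=\omega_0+mA$. Every non-zero subsheaf $F''\subset F'$ lies in $\cF_Y$, so $\theta(F'')\le0$. Moreover $\ch_1(F'')$ is an effective combination of the finitely many vertical prime divisors. By \eqref{eq:thetaY}, the slope $H\cdot\ch_2(F'')/H^2\cdot\ch_1(F'')$ is bounded above by a constant. As the multiplicity and slope of $F'$ take finitely many values, its minimal slope is bounded below.

So the pure sheaf $F^*=\mathcal Ext^1_Y(F',\cO_Y)$ has bounded multiplicity, and its maximal slope is bounded above. By Serre duality,
\[
\deg M^1=\dim\Ext^2(U,F')=\dim\Ext^1(F',U)=h^0(Y,F^*\otimes U).
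\]
On $Y$, embed $U$ as a subbundle of a sum of copies of some $\cO(nH)$. The Le Potier--Simpson estimate \cite[Thm.~3.3.1]{HL} bounds $h^0$ of a pure sheaf in terms of its multiplicity and maximal slope. Applied to $F^*(nH)$, it proves the claim.
\end{proof}

\subsection{Recovering torsion-free sheaves}
Let $\cP_Y$ consist of the objects $I[1]\in\cS$ such that $I$ is a sheaf on $Y$ whose torsion subsheaf lies in $\cF_Y$.

\begin{lem}\label{lem:second}
In $\Coh(Y)[1]$, the pair $(\cP_Y,\cF_Y[1])$ is a crossing, with $\cP_-=\TF(Y)$ and $\cP_+=\cP(\cH)$.
\end{lem}
\begin{proof}
The torsion subsheaf of $I$ gives sequence (1) of Definition~\ref{def:crossing}, and the pair $(\cT_Y,\cF_Y)$ gives sequence (2). Both kinds of extension lie in $\cP_Y$, because $\cF_Y$ is closed under subsheaves and extensions. Clearly $\cP_-=\TF(Y)$.

Let $\cC_1\subset\cC$ consist of the objects supported over a closed subset of $X$ of dimension $\le1$. We show that both $\cP_+$ and $\cP(\cH)$ equal
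\[
\{I[1]\in\cS\mid I\in\cC,\ \Hom(\cC_1,I)=0\}.
\]
Both classes lie in $\cC[1]$, so let $I\in\cC$ with $I[1]\in\cS$.

On $\X$, the category $\cC_1$ is generated under extensions by $\cH^\perp\cap\Coh_{\le1}(\X)$ and $\cH[-1]$. There are no maps to $I$ from the first exactly when $H^0_\X(I)$ is torsion-free. There are none from the second exactly when $\Hom(\cH,I[1])=0$. Together these conditions define $\cP(\cH)$.

On $Y$, the category $\cC_1$ is generated by $\cF_Y[1]$ and $\cT_Y\cap\cC_1$. There are no maps to $I$ from the first exactly when $I$ is a sheaf, that is, $I\in\cT_Y$. There are then none from the second exactly when the torsion of $I$ lies in $\cF_Y$. Together these conditions define $\cP_+$.
\end{proof}

\begin{lem}\label{lem:V}
For $\cS=\cS_V$, the only object of $\cP(\cG)$ is $V[1]$.
\end{lem}
\begin{proof}
We have $V[1]\in\cP(\cG)$, as $\Ext^1(\Coh_{\le1}(\X),V)=0$. Let $E\in\cP(\cG)$. Then $H^{-1}_\X(E)$ embeds in $V$ with $0$-dimensional cokernel, and $H^0_\X(E)$ is $0$-dimensional. Since $\Ext^2(H^0_\X(E),V)=0$, the embedding extends to a triangle $V\to M\to E\to V[1]$ with $M\in\Coh_0(\X)$. The map $M\to E$ vanishes because $M\in\cG$. So $M$ is a summand of $V$, and hence zero.
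\end{proof}

\begin{thrm}\label{thm:mckay}
Put $w_\X=w(\cF_\theta)$ and $w_Y=w(\cF_Y[1])$. The Poisson automorphism
\[
\kappa_0=\exp\{-w_Y,-\}\circ\exp\{w_\X,-\}
\]
of $\Lambda_\theta$ fixes $\TT^c$. For all $\beta\in N_1$ and all vector bundles $V$ on $\X$,
\[
\kappa_0(f_\beta)=Z_\beta(Y_0),\qquad\nu_B(V)\,\kappa_0\bigl(t^{[V[1]]}\bigr)=Z_V(Y_0).
\]
\end{thrm}
\begin{proof}
For $\cS_1$, the class $\cP(\cG)$ is $\theta$-good with series $\sum_\beta f_\beta$, by Lemma~\ref{lem:Gopen} and Theorem~\ref{thm:reexp}. For $\cS_V$, it is $\theta$-good with series $\nu_B(V)t^{[V[1]]}$, by Lemma~\ref{lem:V}. Apply Proposition~\ref{prop:WC} to the crossing $(\cP(\cH,\cG),\cF_\theta)$, and then to the crossing of Lemma~\ref{lem:second}. We find that $\cP(\cH)$ and $\TF(Y_0)$ are $\theta$-good, and that
\[
\exp\{w_\X,-\}\,Z(\cP(\cG))=Z(\cP(\cH))=\exp\{w_Y,-\}\,Z(\TF(Y_0)).
\]
Lemma~\ref{lem:TF} identifies the last series.
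\end{proof}

\section{The correspondence for all crepant resolutions}\label{sec:flops}
Let $Y$ be any projective crepant resolution, with an ample divisor $\omega$. As before, $\cS$ is $\cS_1$ or $\cS_V$.

\subsection{Boundedness of torsion-free sheaves}

\begin{lem}\label{lem:support}
The classes of objects of $\TF(Y)$ form a $\theta_\omega$-bounded set.
\end{lem}
\begin{proof}
Fix a line bundle $L$, and consider the sheaves $I=I_C\otimes L(D)$ with $\dim C\le1$ and $D$ vertical. We have
\[
\theta_\omega(I[1])=\omega\cdot C-\tfrac12\,\omega\cdot(L+D)^2,\qquad
\chi(I[1])=\chi(\cO_C)+(L+D)\cdot C-\chi(L(D)).
\]
The form $\omega\cdot D^2$ is negative definite on vertical divisors, since they cut out contracted curves on a general surface in $|m\omega|$. So $\theta_\omega$ is bounded below, and an upper bound on it leaves finitely many $D$ and finitely many curve classes. For a fixed curve class, $\chi(\cO_C)$ is bounded below. An upper bound on $\chi(I[1])$ then leaves finitely many classes.

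This settles $\cS_1$, because a coset of $N_0$ fixes the non-vertical part of the divisor. For $\cS_V$, choose a full flag in the generic fibre of $V_Y$. It filters $V_Y$ and every $I\in Q_V(\alpha)$, with torsion-free factors of rank one. Corresponding factors agree outside finitely many fibres. So the factors of $I$ have the form just treated, for fixed line bundles $L$.
\end{proof}

\subsection{Crossing a flop}
Let $\pi\colon Y\to\bar Y$ and $\pi^+\colon Y^+\to\bar Y$ form a flop over $X$. By \cite{BrFlop} and \cite[\S\S3.1, 4.4]{VdB}, there is a heart $\Per\subset\cD$ that is a tilt of both $\Coh(Y)$ and $\Coh(Y^+)$. On $Y$ it is $\langle\cF_\pi[1],\cT_\pi\rangle$, and likewise on $Y^+$. On one side the torsion class consists of the sheaves with vanishing $R^1$ over $\bar Y$. On the other it consists of the relatively globally generated sheaves, which also have vanishing $R^1$. The sheaves in $\cF_\pi$ are supported on the flopping curves.

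Let $\cW_\pi\subset\cT_\pi$ and $\Per_0\subset\Per$ consist of the objects supported over finite subsets of $\bar Y$. Then $\Per_0=\langle\cF_\pi[1],\cW_\pi\rangle$.

The torsion class $\cW_\pi\subset\Coh_{\le1}(Y)$ is small for $\theta_\omega$. Indeed, it is constructible and its non-zero objects have positive class. All their quotients have $\chi\ge0$, so upper bounds on $\theta_\omega$ and $\chi$ cut out a bounded family.

\begin{lem}\label{lem:BS}
We have $\cP(\cW_\pi)=\cP(\cW_{\pi^+})$ in $\cD$.
\end{lem}
\begin{proof}
Consider the $E\in\cS$ that are shifted torsion-free sheaves over the complement of a finite subset of $\bar Y$, and satisfy
\begin{equation}\label{eq:per}
\Hom(\Per_0[k],E)=0=\Hom(E,\Per_0[-k-1])\qquad\text{for all }k\ge0 .
\end{equation}
These conditions are symmetric in $Y$ and $Y^+$, so it suffices to show that they define $\cP(\cW_\pi)$. Objects of $\cP(\cW_\pi)$ satisfy them, as one checks on $\cF_\pi[1]$ and $\cW_\pi$.

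Conversely, let $G$ be a sheaf on $Y$ supported over a finite subset of $\bar Y$. It is an extension of objects of $\Per_0[-1]$ and $\Per_0$. So \eqref{eq:per} gives $\Hom(G[k],E)=0=\Hom(E,G[-k])$ for $k\ge1$. It follows that $E$ lies in degrees $[-1,0]$ and that $H^{-1}_Y(E)$ is torsion-free. Finally, \eqref{eq:per} gives $\Hom(\cW_\pi,E)=0$ and $\Hom(E,\cF_\pi)=0$, and the latter means $H^0_Y(E)\in\cW_\pi$.
\end{proof}

\begin{prop}\label{prop:transfer}
The class $\TF(Y)$ is $\theta_\omega$-good. The series $Z_V(Y)$ and $Z_\beta(Y)$ in $\Lambda_\omega$ satisfy exactly the same polynomial relations over $\TT^c$ as the series $Z_V(Y_0)$ and $Z_\beta(Y_0)$ in $\Lambda_\theta$.
\end{prop}
\begin{proof}
If some formal sums lie in two of our completions, then their products are the same in both, since each coefficient is the same finite sum. For $Y=Y_0$, the proposition therefore follows from the proof of Theorem~\ref{thm:mckay} and from Lemma~\ref{lem:support}.

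Assume it for $Y$, and let $Y^+$ be a flop, with ample divisor $\omega^+$. Write $\cP$ for the class in Lemma~\ref{lem:BS}. By Proposition~\ref{prop:WC} for the crossing $(\cP(0,\cW_\pi),\cW_\pi)$, the class $\cP$ is $\theta_\omega$-good, and
\[
Z(\TF(Y))=\exp\{w(\cW_\pi),-\}\,Z(\cP).
\]
By Lemma~\ref{lem:crossing} on $Y^+$, every object of $\cP$ is an extension of an object of $\cW_{\pi^+}$ by one of $\TF(Y^+)$. By Lemma~\ref{lem:support}, the classes of $\cP$ are then $\theta_{\omega^+}$-bounded, so $\cP$ is also $\theta_{\omega^+}$-good. Proposition~\ref{prop:WC} on $Y^+$ shows that $\TF(Y^+)$ is $\theta_{\omega^+}$-good, and that
\[
Z(\TF(Y^+))=\exp\{w(\cW_{\pi^+}),-\}\,Z(\cP).
\]
The two exponentials are ring automorphisms of $\Lambda_\omega$ and of $\Lambda_{\omega^+}$. They fix $\TT^c$ and do not depend on $\cS$. By Lemma~\ref{lem:TF}, the series of $Y$ and of $Y^+$ thus satisfy the same relations as the series $Z(\cP)$.
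\end{proof}

\subsection{The crepant resolution correspondence}

\begin{lem}\label{lem:generate}
The classes of the vector bundles $V$ on $\X$ with $\nu_B(V)\ne0$ generate $N$.
\end{lem}
\begin{proof}
Vector bundles generate $N$, and they form an open substack of $\mathfrak M$. On a dense open subset of an irreducible component of a scheme, the Behrend function is, up to sign, the sum of the multiplicities of the components of the normal cone that dominate it \cite[\S1]{Beh}. This is non-zero. Applying this to a smooth atlas, we see that every vector bundle deforms to one with $\nu_B\ne0$.
\end{proof}

\begin{thrm}\label{thm:main}
Let $\X$ be a CY3 orbifold, and let $Y$ be a projective crepant resolution of $X$ with ample divisor $\omega$. There is a unique field homomorphism $\kappa\colon\Frac\TT\to\Frac\Lambda_\omega$ with $\nu_B(V)\,\kappa(t^{[V[1]]})=Z_V(Y)$ for every vector bundle $V$ on $\X$. It fixes $\TT^c$, and $\kappa(f_\beta)=Z_\beta(Y)$ for every $\beta\in N_1$.
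\end{thrm}
\begin{proof}
Uniqueness follows from Lemma~\ref{lem:generate}. Let $\mathcal R$ be the polynomial ring over $\TT^c$ with one variable $x_V$ for each vector bundle with $\nu_B(V)\ne0$. Define $\TT^c$-algebra maps
\[
\phi\colon\mathcal R\to\TT,\quad x_V\mapsto t^{[V[1]]},\qquad
\psi\colon\mathcal R\to\Lambda_\omega,\quad x_V\mapsto Z_V(Y)/\nu_B(V).
\]
They have the same kernel, by Theorem~\ref{thm:mckay} and Proposition~\ref{prop:transfer}. The image of $\phi$ has fraction field $\Frac\TT$, by Lemma~\ref{lem:generate}. So there is a field homomorphism $\kappa$ with $\kappa\phi=\psi$, and it fixes $\TT^c$. If $\nu_B(V)=0$, then $Z_V(Y_0)=0$, and hence $Z_V(Y)=0$.

Write $f_\beta=\phi(p)/\phi(p')$ with $p,p'\in\mathcal R$. By Theorem~\ref{thm:mckay}, the relation $p'Z_\beta=p$ holds for the series of $Y_0$. By Proposition~\ref{prop:transfer}, $\psi(p')Z_\beta(Y)=\psi(p)$. That is, $\kappa(f_\beta)=Z_\beta(Y)$.
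\end{proof}

\appendix

\section{An example: the failure of rationality}\label{sec:example}
Let $\X\subset\PP(1,1,1,6,9)$ be a general hypersurface of degree $18$. It has one stacky point $p$, of type $\frac13(1,1,1)$. Its crepant resolution is a smooth Weierstrass model $Y\to\PP^2$, and $f$ contracts the section $D\cong\PP^2$. Let $\ell$ be the class of a line in $D$, let $F$ denote a fibre, and let $H$ be the pullback of $\cO_{\PP^2}(1)$. We have $D\cdot\ell=-3$ and $D\cdot F=1$, and $A=\cO_\X(3)$ pulls back to $D+3H$.

The change of variables is explicit here. Put $\tau_j=-Z_{\cO(j)}(Y)/t^{[\cO(j)[1]]}$. By Remark~\ref{rmk:line}, this is a sum over $n\in\Z$ of twists of $DT_{\mathrm{exc}}(Y)$. It depends only on $j$ modulo $3$, because $\kappa$ fixes $\TT^c$. The simple sheaves $S_j=\cO_p(j)$ generate $N_0$, and the Koszul complex gives $[S_j]=[\cO(j)]-3[\cO(j-1)]+3[\cO(j-2)]-[\cO(j-3)]$. Hence
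\[
\kappa\bigl(t^{[S_j]}\bigr)=t^{[S_j]}\,(\tau_{j-1}/\tau_{j-2})^3 .
\]

For $\epsilon\in\{0,1\}$, let $DT_\epsilon\in\Q(\!(q)\!)[\![Q]\!]$ be the series whose coefficient of $Q^dq^n$ counts subschemes $C\subset Y$ of curve class $\epsilon F+d\ell$ with $\chi(\cO_C)=n$. Then $DT_1/DT_0$ is the right side of \eqref{eq:BCY} for the fibre class.

\begin{prop}\label{prop:irrational}
The series $DT_1/DT_0$ is not the expansion of a rational function of $Q$ and $q$.
\end{prop}
\begin{proof}
Put $m(d)=d(3-d)/2$ and $n(d)=d(d+3)/2$. Let $C$ have curve class $\epsilon F+d\ell$. As $(D+3H)\cdot C=\epsilon$, its curve components lie in $D$, except for one fibre of multiplicity one when $\epsilon=1$. If $d=0$, then $\chi(\cO_C)\ge0$.

We claim that $\chi(\cO_C)\ge m(d)-\epsilon$ for $d\ge1$. Consider the residual sequence
\[
0\to\cO_{C'}(-D)\to\cO_C\to\cO_{C\cap D}\to0 .
\]
Let $e\ge1$ be the degree of $C\cap D$, and put $d'=d-e$. Then
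\[
\chi(\cO_C)\ge m(e)+\chi(\cO_{C'})+3d'-\epsilon .
\]
If $d'>0$, induction bounds this below by $m(d)+ed'+3d'-2\epsilon>m(d)-\epsilon$. If $d'=0$, it is at least $m(d)-\epsilon$. This proves the claim.

For $\epsilon=1$, equality holds exactly when $C$ is the union of a fibre $F$ and a plane curve of degree $d$ through the point $x=F\cap D$. These curves are parametrised bijectively by a $\PP^{n(d)-1}$-bundle over $\PP^2$. Their ideals are non-split extensions
\[
0\to J\to I_C\to K\to0,\qquad J=I_F(-D),\quad K=\cO_D(-d).
\]
We have $\ext^1(J,J)=h^0(N_F)=2$ and $\ext^1(K,K)=0$. Duality for $D\subset Y$ gives $\Ext^i(K,J)=H^{i-1}(D,I_x(d))$. So $\ext^1(K,J)=n(d)$ and $\ext^1(J,K)=\ext^2(K,J)=0$. In the spectral sequence of the filtration, the extension class is a boundary. Therefore $\ext^1(I_C,I_C)\le n(d)+1$. The Hilbert scheme is thus smooth of dimension $n(d)+1$, and its DT invariant is $(-1)^{n(d)+1}3n(d)\ne0$.

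Write $DT_1/DT_0=\sum a_d(q)Q^d$ and $DT_0=\sum b_d(q)Q^d$. Then $\ord a_0\ge0$, $\ord b_0=0$ and $\ord b_d\ge m(d)$. We show by induction that $\ord a_d=m(d)-1$ for $d\ge1$. The sum $\sum_ja_jb_{d-j}$ has order exactly $m(d)-1$. The term $j=0$ has order $\ge m(d)$. A term with $0<j<d$ has order at least $m(d)-1+j(d-j)$. So the term $j=d$ has order $m(d)-1$.

Thus $\ord a_d$ decreases quadratically in $d$. The coefficients of a rational function satisfy a linear recurrence over $\Q(q)$, so their orders decrease at most linearly.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BCR} S.~V. Beentjes, J.~Calabrese and J.~V. Rennemo, \emph{A proof of the Donaldson--Thomas crepant resolution conjecture}, Invent. Math. 229 (2022); arXiv:1810.06581.
\bibitem{Beh} K.~Behrend, \emph{Donaldson--Thomas type invariants via microlocal geometry}, Ann. of Math. 170 (2009).
\bibitem{BrFlop} T.~Bridgeland, \emph{Flops and derived categories}, Invent. Math. 147 (2002).
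\bibitem{BrK3} T.~Bridgeland, \emph{Stability conditions on K3 surfaces}, Duke Math. J. 141 (2008).
\bibitem{BrHall} T.~Bridgeland, \emph{An introduction to motivic Hall algebras}, Adv. Math. 229 (2012).
\bibitem{BKR} T.~Bridgeland, A.~King and M.~Reid, \emph{The McKay correspondence as an equivalence of derived categories}, J. Amer. Math. Soc. 14 (2001).
\bibitem{BrSh} M.~Brown and I.~Shipman, \emph{The McKay correspondence, tilting equivalences, and rationality}, arXiv:1312.3918.
\bibitem{BCY} J.~Bryan, C.~Cadman and B.~Young, \emph{The orbifold topological vertex}, Adv. Math. 229 (2012).
\bibitem{BP} J.~Bryan and S.~Pietromonaco, \emph{Gopakumar--Vafa invariants for local Calabi--Yau orbifolds of $A_N$-type}, arXiv:2608.22134.
\bibitem{BS} J.~Bryan and D.~Steinberg, \emph{Curve counting invariants for crepant resolutions}, Trans. Amer. Math. Soc. 368 (2016).
\bibitem{CalFlop} J.~Calabrese, \emph{Donaldson--Thomas invariants and flops}, J. Reine Angew. Math. 716 (2016).
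\bibitem{CalCRC} J.~Calabrese, \emph{On the crepant resolution conjecture for Donaldson--Thomas invariants}, J. Algebraic Geom. 25 (2016).
\bibitem{CT} J.-C. Chen and H.-H. Tseng, \emph{A note on derived McKay correspondence}, Math. Res. Lett. 15 (2008).
\bibitem{HL} D.~Huybrechts and M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge Univ. Press, 2010.
\bibitem{Joy} D.~Joyce, \emph{Configurations in abelian categories III. Stability conditions and identities}, Adv. Math. 215 (2007).
\bibitem{JS} D.~Joyce and Y.~Song, \emph{A theory of generalized Donaldson--Thomas invariants}, Mem. Amer. Math. Soc. 217 (2012).
\bibitem{Kol} J.~Koll\'ar, \emph{Flops}, Nagoya Math. J. 113 (1989).
\bibitem{KS} M.~Kontsevich and Y.~Soibelman, \emph{Stability structures, motivic Donaldson--Thomas invariants and cluster transformations}, arXiv:0811.2435.
\bibitem{Lie} M.~Lieblich, \emph{Moduli of complexes on a proper morphism}, J. Algebraic Geom. 15 (2006).
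\bibitem{Nag} K.~Nagao, \emph{Donaldson--Thomas theory and cluster algebras}, Duke Math. J. 162 (2013).
\bibitem{Nir} F.~Nironi, \emph{Moduli spaces of semistable sheaves on projective Deligne--Mumford stacks}, arXiv:0811.1949.
\bibitem{OS} M.~Olsson and J.~Starr, \emph{Quot functors for Deligne--Mumford stacks}, Comm. Algebra 31 (2003).
\bibitem{PT} R.~Pandharipande and R.~P. Thomas, \emph{Curve counting via stable pairs in the derived category}, Invent. Math. 178 (2009).
\bibitem{Pol} A.~Polishchuk, \emph{Constant families of t-structures on derived categories of coherent sheaves}, Mosc. Math. J. 7 (2007).
\bibitem{Ross} D.~Ross, \emph{Donaldson--Thomas theory and resolutions of toric transverse A-singularities}, arXiv:1409.7011.
\bibitem{TodaFlop} Y.~Toda, \emph{Curve counting theories via stable objects II: DT/ncDT flop formula}, J. Reine Angew. Math. 675 (2013).
\bibitem{TodaP2} Y.~Toda, \emph{Stable pair invariants on Calabi--Yau threefolds containing $\mathbb P^2$}, Geom. Topol. 20 (2016); arXiv:1410.3574.
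\bibitem{TodaHall} Y.~Toda, \emph{Hall algebras in the derived category and higher rank DT invariants}, Algebr. Geom. 7 (2020); arXiv:1601.07519.
\bibitem{VdB} M.~Van den Bergh, \emph{Three-dimensional flops and noncommutative rings}, Duke Math. J. 122 (2004).
\end{thebibliography}

\end{document}
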